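\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\gen}[1]{\langle #1\rangle}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Zg}{Zg}

\begin{document}
\title[Tameness and the Ziegler spectrum]{Tame algebras and the sobriety of the Ziegler spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite-dimensional algebra over an uncountable algebraically closed field is tame
if and only if its Ziegler spectrum is sober, and if and only if every indecomposable pure-injective
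module has a dual. We also construct a ring whose left and right Ziegler spectra are not homeomorphic.
For persistence modules indexed by $\R^n$, over any field, the spectrum is sober only when $n=1$.
\end{abstract}
\maketitle

\section{Introduction}
Let $k$ be a field and write $D=\Hom_k(-,k)$. Algebras are unital $k$-algebras, modules are left
modules, and right $R$-modules are regarded as $R^\op$-modules.
An additive functor from $R$-modules to abelian groups is \emph{coherent} if it commutes with products
and direct limits. A module is \emph{pure-injective} if every finitely solvable system of linear
equations in it is solvable. The \emph{Ziegler spectrum} $\Zg R$ is the space whose \emph{points} are the
isomorphism classes of indecomposable pure-injective modules, and which has as a base the sets
\[
(F)=\{N\in\Zg R : F(N)\ne0\}
\]
with $F$ coherent \cite{Z}. We write $\gen{M}$ for the class of modules annihilated by every coherent functor
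which annihilates $M$. A \emph{dual} of a point $E\in\Zg R$ is a point $N\in\Zg R^\op$ with
$\gen{N}=\gen{DE}$. A space is \emph{sober} if each irreducible closed subset is the closure
of a point, called a \emph{generic} point; uniqueness is not required.

Crawley-Boevey \cite{CBpers} showed that a persistence module with the descending chain condition on images
and kernels is a direct sum of interval modules, and that this chain condition is the same as
$\Sigma$-pure-injectivity. When there is no chain condition, or when there are several parameters, the
Ziegler spectrum offers a substitute for the barcode. Any module $M$ has a support, the
closed set of points in $\gen{M}$, and for a direct sum of interval modules this is the closure of the set of bars.
Two simple features of barcodes now become questions. Is an irreducible support always the
support of one indecomposable? Does each indecomposable have a dual, in the way that a bar in
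persistent homology corresponds to a bar in persistent cohomology \cite{dSMV}?
These questions go back to Herzog \cite{H93}. We show that the answer to both is governed by
Drozd's division of algebras into tame and wild.

\begin{thm}
\label{t:main}
For a finite-dimensional algebra $\Lambda$ over an uncountable algebraically closed field,
the following are equivalent.

(i) $\Lambda$ is tame.

(ii) $\Zg\Lambda$ is sober.

(iii) Every point of $\Zg\Lambda$ has a dual.
\end{thm}

In particular, whether $\Lambda$ is tame depends only on the topological space $\Zg\Lambda$.
Characterizations of tameness by infinite-dimensional modules were given by Crawley-Boevey \cite{CBgen}
and Krause \cite{K01}; they use further structure, such as the length of a module over its endomorphism ring.

Herzog proved that the left and right spectra of any ring have isomorphic lattices of closed sets,
and that both are sober if the ring is countable \cite{H93}. Thus the field in
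Theorem~\ref{t:main} has to be uncountable. Sobriety was also known for rings with Krull-Gabriel dimension,
see \cite[Chap.~5]{P}, for Pr\"ufer domains \cite{G} and for serial rings \cite{GP}.
To our knowledge it was not known for tame algebras in general, and no ring was known for which it fails.
When both spectra are sober, they become homeomorphic on identifying points with the same closure.
This too can fail.

\begin{thm}
\label{t:asym}
Over any field there is an algebra whose left and right Ziegler spectra are not homeomorphic,
even after identifying points with the same closure.
\end{thm}

Persistence modules indexed by a poset are the modules for a $k$-linear category, so they also have a Ziegler spectrum;
see \cite{BBS} for an account of them from this algebraic viewpoint. Here the indexing set can supply the uncountability.

\begin{thm}
\label{t:pers}
Let $k$ be any field.

(a) For persistence modules indexed by a totally ordered set, the Ziegler spectrum is Hausdorff, and its points
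are the interval modules.

(b) For persistence modules indexed by $\R^n$ with $n\ge2$, the Ziegler spectrum is not sober, and it has a point with no dual.
\end{thm}

Part (a) is easy, and is included for comparison.

The functorial filtration method of \cite{CBpers} cuts a functor into explicit subquotients, and needs a list of the
indecomposables. No such list is available for a general tame algebra. We use only that each of its indecomposables
depends on at most one parameter, and deduce that on an irreducible closed set countably many functors suffice.
A form of Herzog's argument then gives a generic point. The description of coherent functors which we use for this
is closely related to Krause's description of closed sets by ideals of maps \cite{K01}.
For the converse we start from a quiver whose vertices are the countable ordinals. Uncountable graphs of this kind were used by
Abrams, Bell and Rangaswamy \cite{ABR} to obtain prime regular rings which are not primitive. We work
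with the path algebra rather than the Leavitt path algebra, and the difference between its left and right modules is essential.
The passage to wild algebras follows Prest \cite{Pemb}.

\section{Types}
We recall some standard material from \cite{Z,H93,P}. A \emph{pp formula} in variables
$v_1,\dots,v_n$ asserts the solvability of a finite system of homogeneous $R$-linear equations in the $v_i$ and some
further unknowns. The coherent functors form an abelian category, and up to isomorphism they are the quotients
$\phi/\psi$ given by pp formulas $\psi\le\phi$. The coherent subquotients of $\phi/\psi$ are the
$\phi'/\psi'$ with $\psi\le\psi'\le\phi'\le\phi$. A class of modules is \emph{definable} if it is the
class annihilated by some set of coherent functors. We need four facts.

\smallskip
(F1) Taking points gives a bijection from definable classes to closed subsets of $\Zg R$. Points have local
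endomorphism rings. The pure-injective hull of $M$ belongs to $\gen{M}$, and it is a summand of any pure-injective
module in which $M$ is pure.

\smallskip
(F2) If $F$ and $H$ are coherent and $(H)\subseteq(F)$, then $H$ has a finite filtration whose factors are coherent subquotients of $F$.
See \cite{H97,K97}.

\smallskip
(F3) Given finitely presented right and left modules $W$ and $Y$, and $z\in W\otimes_R Y$, let $F_z$ and $F^\op_z$ be the images of
\begin{align*}
\Hom(Y,-)&\to W\otimes_R-, & g&\mapsto(1\otimes g)z,\\
\Hom(W,-)&\to -\otimes_R Y, & g&\mapsto(g\otimes1)z.
\end{align*}
These are coherent, and every coherent functor on left or right modules is of the corresponding form.
We have $F_z(M)=0$ if and only if $F^\op_z(DM)=0$, and symmetrically.
Consequently $DM\in\gen{N}$ if and only if $M\in\gen{DN}$, and there is a lattice isomorphism $C\mapsto DC$ between the
closed subsets of $\Zg R$ and of $\Zg R^\op$, which takes the points of $\gen{M}$ to the points of $\gen{DM}$.

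\smallskip
(F4) Let $\X$ be a definable class, and $L$ the lattice of pp formulas in $n$ variables modulo equivalence on $\X$.
The \emph{type} of an $n$-tuple in a module in $\X$ is the filter of formulas which it satisfies.
Call a filter \emph{irreducible} if it is proper and is not the intersection of two strictly larger filters.
The irreducible filters in $L$ are exactly the types of non-zero tuples in points of $\X$.
If a non-zero tuple in a point $N$ has the same type as a tuple in a pure-injective module $M$, then $N$ is isomorphic to a summand of $M$.

\smallskip
By (F3), a dual of $E$ is the same as a generic point of the irreducible closed set $D\overline{\{E\}}$. Thus
\begin{equation}
\label{e:soberdual}
\text{if $\Zg R^\op$ is sober, then every point of $\Zg R$ has a dual.}
\end{equation}

\begin{lem}
\label{l:zorn}
Let $f:L'\to L$ be a map of lattices which preserves binary meets, and let $q$ be a filter in $L$ such that $p=f^{-1}(q)$
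is an irreducible filter. Then $p=f^{-1}(q')$ for some irreducible filter $q'\supseteq q$.
\end{lem}

\begin{proof}
By Zorn's lemma there is a filter $q'\supseteq q$ which is maximal subject to $f^{-1}(q')=p$.
If it were the intersection of two strictly larger filters, their inverse images would be filters strictly larger than $p$ with intersection $p$.
\end{proof}

Given a closed set $C$, we say that a functor is \emph{null} on $C$ if it annihilates every point of $C$.

\begin{lem}
\label{l:common}
If $C$ is irreducible and $F,G$ are coherent functors which are not null on $C$, then they have a common coherent subquotient which is not null on $C$.
\end{lem}

\begin{proof}
The set $(F)\cap(G)$ meets $C$, so it contains a basic open set $(H)$ which meets $C$. By (F2), $H$ has a non-null
subquotient $H'$ which is a subquotient of $F$. Since $(H')\subseteq(G)$, a second use of (F2) gives a non-null subquotient of $H'$ which is a subquotient of $G$.
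\end{proof}

The next lemma is a variant of Herzog's theorem on closed sets with a countable base.

\begin{lem}
\label{l:generic}
Let $C$ be an irreducible closed set. Suppose that $F_1,F_2,\dots$ are coherent functors, none of them null on $C$,
and that every non-empty open subset of $C$ contains $(F_i)\cap C$ for some $i$. Then $C$ has a generic point.
\end{lem}

\begin{proof}
Using Lemma~\ref{l:common} repeatedly, choose pp formulas
\[
\psi_1\le\psi_2\le\dots\le\phi_2\le\phi_1
\]
such that $\phi_i/\psi_i$ is a non-null subquotient of $F_i$. Let $L$ be the lattice in (F4) for the definable class
corresponding to $C$. In $L$ we have $\psi_j<\phi_i$ for all $i,j$. Apply Lemma~\ref{l:zorn} to the inclusion of the chain formed by
these formulas, with $q$ the filter generated by the $\phi_i$. By (F4) we obtain a point $N\in C$ with a tuple which satisfies every $\phi_i$ and no $\psi_i$.
Thus $F_i(N)\neq0$ for all $i$, so $N$ lies in every non-empty open subset of $C$.
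\end{proof}

Let $\Phi$ be a functor from a definable class $\X$ of $S$-modules to $R$-modules. We call it \emph{definable} if
$\Phi X$ is the set of solutions in $X^n$ of a fixed pp formula, and multiplication by each element of $R$ is defined by a fixed pp formula.
In this case pp formulas for $\Phi X$ translate into pp formulas for $X$. It follows that $\Phi$ preserves pure-injectivity, and that
$\Phi X'\in\gen{\Phi X}$ whenever $X'\in\gen{X}$. The following is essentially in \cite{Pemb}.

\begin{lem}
\label{l:lift}
If $\Phi$ is definable, $X\in\X$, and $N$ is a point of $\gen{\Phi X}$, then $N$ is a summand of $\Phi X'$ for some point $X'$ of $\gen{X}$.
\end{lem}

\begin{proof}
Let $L'$ be the lattice of pp formulas over $R$ in one variable, $L$ the lattice of pp formulas over $S$ in $n$ variables modulo equivalence on $X$, and
$f:L'\to L$ the translation. Let $p$ be the type of a non-zero element of $N$, and $q$ the filter generated by $f(p)$.
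If $f(\psi)\in q$, then some $\phi\in p$ implies $\psi$ in $\Phi X$, hence in $N$, so $\psi\in p$. Thus $f^{-1}(q)=p$.
By Lemma~\ref{l:zorn} and (F4), there is a point $X'$ of $\gen{X}$ such that $\Phi X'$ has an element of type $p$.
As $\Phi X'$ is pure-injective, it has $N$ as a summand.
\end{proof}

\section{Subfields}
In this section and the next, $k$ is algebraically closed and $\Lambda$ is a finite-dimensional algebra which is \emph{tame}.
This means that for each $d$ there are finitely many $\Lambda$-$k[t]$-bimodules $B$, free of rank $d$ over $k[t]$, such that
every indecomposable module of dimension $d$ is isomorphic to $B/B(t-\lambda)$ for one of these $B$ and some $\lambda\in k$; see \cite{CBbocs}.
Finite representation type is included. The bimodules $\Hom_{k[t]}(B,k[t])$ do the same for $\Lambda^\op$.

Choose bases for $\Lambda$ and for these countably many bimodules, and let $k_0$ be a countable algebraically closed subfield of $k$
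containing the structure constants of $\Lambda$ and the coefficients of the matrices giving its action on the bimodules.
A \emph{small} field is a countable algebraically closed subfield $\ell$ of $k$ containing $k_0$. We then have
$\Lambda=\Lambda_\ell\otimes_\ell k$, and a module is \emph{defined over $\ell$} if it is isomorphic to $Y_\ell\otimes_\ell k$
for a finite-dimensional $\Lambda_\ell$-module $Y_\ell$. Any finite-dimensional module is defined over some small field.

\begin{lem}
\label{l:factor}
Let $\ell$ be small, let $Y$ be a module defined over $\ell$, and let $Y'$ be a finite-dimensional indecomposable which is not defined over $\ell$.
Then any homomorphism $Y\to Y'$ factors through a module defined over $k_0$.
\end{lem}

\begin{proof}
Write $Y'=B/B(t-\lambda)$. Then $\lambda\notin\ell$, so $\lambda$ is transcendental over $\ell$.
In suitable bases $\Hom(Y,Y')$ is the solution space of a homogeneous linear system with coefficients in $\ell[\lambda]$,
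so it is spanned by matrices $g$ with entries in $\ell[\lambda]$. Replacing $\lambda$ by $t$ in such a $g$ gives a $\Lambda$-homomorphism
$Y\to B$ which lifts $g$. Its image lies in the span of finitely many vectors $bt^j$, with $b$ in the chosen basis of $B$,
and the $\Lambda$-submodule generated by these vectors is finite-dimensional and defined over $k_0$.
Finally, the maps which factor through modules defined over $k_0$ form a subspace.
\end{proof}

We now allow arbitrary additive functors $F$ on finite-dimensional modules. Such a functor extends uniquely to a functor on all modules which
commutes with direct limits, and $F\mapsto F(N)$ is exact and preserves direct sums for each module $N$.
Thus the functors which are null on a closed set are closed under subquotients and sums.

For $\ell$ small, let $F_\ell$ be the subfunctor of $F$ generated by the groups $F(Z)$ with $Z$ defined over $\ell$.
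Thus $F/F_\ell$ vanishes on the modules defined over $\ell$.
We say that $\ell$ is \emph{good} for a closed set $C$ provided that, for each coherent functor $F$, if $F_\ell$ is null on $C$ then so is $F$.
A small field containing a good field is good.

\begin{lem}
\label{l:good}
Every irreducible closed subset $C$ of $\Zg\Lambda$ has a good field.
\end{lem}

\begin{proof}
We may assume that $k_0$ is not good, so there is a non-null coherent functor $F$ with $F_{k_0}$ null.
Write $F$ as a quotient of $\Hom(Y,-)$ with $Y$ finite-dimensional, and choose a small field $\ell$ over which $Y$ is defined.
By Lemma~\ref{l:factor}, $F/F_{k_0}$ vanishes on the finite-dimensional indecomposables which are not defined over $\ell$.

Suppose that $\ell$ is not good either, say $G$ is coherent and non-null with $G_\ell$ null.
By Lemma~\ref{l:common}, $F$ and $G$ have a common non-null subquotient $H$. Intersecting with $F_{k_0}$ and with $G_\ell$
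gives null subfunctors $H_1$ and $H_2$ of $H$ such that $H/H_1$ is a subquotient of $F/F_{k_0}$ and $H/H_2$ is a subquotient of $G/G_\ell$.
Then $H/(H_1+H_2)$ vanishes on every finite-dimensional indecomposable, whether or not it is defined over $\ell$.
Hence $H=H_1+H_2$ is null, a contradiction.
\end{proof}

\begin{lem}
\label{l:ends}
Let $\ell$ be good for both $C$ and $DC$. Any coherent functor which is not null on $C$ has a non-null subquotient of the form
$F_z$ with $z\in W\otimes_\Lambda Y$, where $W$ and $Y$ are defined over $\ell$.
\end{lem}

\begin{proof}
Write the functor as $F_z$ with $z\in W\otimes_\Lambda Y$. Its subfunctor $(F_z)_\ell$ is the sum of the $F_{z'}$, where $z'=(1\otimes g)z$ and $g$ runs through the maps from
$Y$ to modules defined over $\ell$. One of these is non-null, so we may assume that $Y$ is defined over $\ell$.

Now $F^\op_z$ is not null on $DC$ by (F3). The same argument gives a map $g$ from $W$ to a right module defined over $\ell$ such that
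$F^\op_{z''}$ is not null on $DC$, where $z''=(g\otimes1)z$. Then $F_{z''}$ is not null on $C$, and it is a quotient of $F_z$.
\end{proof}

\section{Coefficients}
Although the modules $W$ and $Y$ in Lemma~\ref{l:ends} are defined over $\ell$, the element $z$ may involve any number of transcendentals.
We remove them next. Write $W=W_\ell\otimes_\ell k$ and $Y=Y_\ell\otimes_\ell k$, and
\[
z=c_1z_1+\dots+c_mz_m
\]
with $z_i\in W_\ell\otimes_{\Lambda_\ell}Y_\ell$ and with $c_1,\dots,c_m\in k$ linearly independent over $\ell$.

\begin{lem}
\label{l:coeff}
If $\ell$ is good for $C$ and $N\in C$, then $F_z(N)=0$ if and only if $F_{z_i}(N)=0$ for all $i$.
\end{lem}

\begin{proof}
For any module $M$, put $H(M)=\Hom(Y,M)$ and $H'(M)=W\otimes_\Lambda M$, and regard $z$ and the $z_i$ as natural linear maps $H(M)\to H'(M)$.
If the $z_i$ vanish on $H(N)$, then so does $z$. We prove the converse.

Let $A=\ell[c_1,\dots,c_m]\subseteq k$ and $\OO=A\otimes_\ell k$. Since $\ell$ is algebraically closed, $\OO$ is a domain, and it is a finitely generated $k$-algebra.
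Let $\mm$ be the kernel of the multiplication map $\OO\to k$. For $n\ge1$ the algebra $\OO/\mm^n$ is finite-dimensional and local, and we let $K_n(M)$ be the kernel of
\[
\tilde z=\sum_i(c_i\otimes1)\otimes z_i:\ \OO/\mm^n\otimes_kH(M)\to\OO/\mm^n\otimes_kH'(M).
\]
This is a coherent functor of $M$, and $K_1(M)$ is the kernel of $z$.

Suppose that $M=M_\ell\otimes_\ell k$ is defined over $\ell$. The non-zero elements of $A$ do not lie in $\mm$, so $\OO/\mm^n$ is an algebra over the
field of fractions $Q$ of $A$. The displayed map is obtained by extension of scalars from the $Q$-linear map
\[
\sum_ic_i\otimes z_i:\ Q\otimes_\ell\Hom(Y_\ell,M_\ell)\to Q\otimes_\ell(W_\ell\otimes_{\Lambda_\ell}M_\ell).
\]
If this has kernel $K$, then $K_n(M)=\OO/\mm^n\otimes_QK$, so $K_n(M)\to K_1(M)$ is onto.
Thus the coherent functor $J=\Coker(K_n\to K_1)$ has $J_\ell=0$. Since $\ell$ is good, $J$ is null on $C$.
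Hence $K_n(N)\to K_1(N)$ is onto for all $n$.

Now assume that $z$ vanishes on $H(N)$. Let $\Xi$ be the finite-dimensional space of linear maps $H(N)\to H'(N)$ spanned by the $z_i$,
and consider $\tilde z$ as an element of $\OO\otimes_k\Xi$. By assumption it lies in $\mm\otimes\Xi$. Suppose that it lies in $\mm^n\otimes\Xi$, with $n\ge 1$.
Any $h\in H(N)=K_1(N)$ lifts to an element $\tilde h\in K_{n+1}(N)$, and $\tilde h-1\otimes h$ belongs to $\mm/\mm^{n+1}\otimes H(N)$, so is killed by $\tilde z$.
Therefore $\tilde z(1\otimes h)=0$ modulo $\mm^{n+1}$. As $h$ is arbitrary, $\tilde z\in\mm^{n+1}\otimes\Xi$.
By induction and Krull's intersection theorem, $\tilde z=0$. The elements $c_i\otimes1$ are linearly independent over $k$, so every $z_i$ vanishes on $H(N)$.
\end{proof}

\begin{lem}
\label{l:tame}
The space $\Zg\Lambda$ is sober.
\end{lem}

\begin{proof}
Let $C$ be an irreducible closed set. Then $DC$ is also irreducible, so by Lemma~\ref{l:good} for $\Lambda$ and $\Lambda^\op$
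there is a small field $\ell$ which is good for both. By Lemmas~\ref{l:ends} and~\ref{l:coeff}, each non-empty open subset of $C$
contains a non-empty set $(F_z)\cap C$ with $z\in W_\ell\otimes_{\Lambda_\ell}Y_\ell$, for finite-dimensional right and left $\Lambda_\ell$-modules $W_\ell$ and $Y_\ell$.
Since $\ell$ is countable, there are only countably many such functors up to isomorphism, and Lemma~\ref{l:generic} applies.
\end{proof}

\section{Ordinals}
Now let $k$ be any field. Consider the quiver whose vertices are the countable ordinals, with one arrow
$p_{\beta\alpha}$ from $\alpha$ to $\beta$ whenever $\alpha<\beta$. Let $J$ be its path algebra, with trivial paths $e_\alpha$ and
$p_{\beta\alpha}=e_\beta p_{\beta\alpha}e_\alpha$, and let $\Gamma=k1\oplus J$. This algebra has dimension $\aleph_1$.
Note that only countably many paths end at a given vertex.

Let $U$ be the $\Gamma$-module with basis $(u_\alpha)$, where $e_\alpha U=ku_\alpha$ and $p_{\beta\alpha}u_\alpha=u_\beta$.
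Any non-zero submodule contains $u_\beta$ for all sufficiently large $\beta$, so $U$ is uniform. Its injective hull $E$ is therefore
a point of $\Zg\Gamma$, and $e_\alpha E\neq0$ for all $\alpha$.

For a right module $N$ we write $N_\alpha=Ne_\alpha$, and consider the condition
\[
(*)\qquad\text{for each $\alpha$, the map }\bigoplus_{\beta>\alpha}N_\beta\to N_\alpha,\quad(n_\beta)\mapsto\sum_\beta n_\beta p_{\beta\alpha},\text{ is injective.}
\]

\begin{lem}
\label{l:star}
Every module in $\gen{DE}$ satisfies $(*)$.
\end{lem}

\begin{proof}
For $\alpha<\beta_1<\dots<\beta_n$, right multiplication by the arrows embeds $\bigoplus_i\Gamma e_{\beta_i}$ in $\Gamma e_\alpha$.
Since $E$ is injective, the map $e_\alpha E\to\bigoplus_ie_{\beta_i}E$ is onto. Thus $DE$ satisfies $(*)$, and this
condition is the vanishing of a set of coherent functors.
\end{proof}

\begin{lem}
\label{l:flat}
A right module $N$ satisfying $(*)$ is flat.
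\end{lem}

\begin{proof}
For a finite set $Q$ of vertices, let $e_Q=\sum_{\alpha\in Q}e_\alpha$. The right ideal $J$ is the directed union of the summands $e_Q\Gamma$, so
$\Gamma/J\cong k$ is flat, and hence so is $N/NJ$. It remains to consider $NJ=\bigoplus_\alpha N_\alpha$.

Let $\Gamma_Q\subseteq e_Q\Gamma e_Q$ be the path algebra of the full subquiver on $Q$. This is a finite quiver without oriented cycles, so $(*)$ implies that $Ne_Q$ is a
projective $\Gamma_Q$-module. Thus $Ne_Q\otimes_{\Gamma_Q}e_Q\Gamma$ is a projective $\Gamma$-module. The direct limit of these modules maps onto $NJ$.
It also maps injectively, because $\sum n_i\otimes p_i$ becomes $(\sum n_ip_i)\otimes e_Q$ once $Q$ contains all vertices on the paths $p_i$.
\end{proof}

\begin{lem}
\label{l:nodual}
If $N$ is a point satisfying $(*)$, then $N_\gamma=0$ for some $\gamma$. Consequently $E$ has no dual.
\end{lem}

\begin{proof}
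We may assume that $N_0\neq0$. Any countable subset of $NJ$ generates a submodule of countable dimension. Let $N^1$ be generated by a non-zero element of $N_0$.
Given a submodule $N^i\subseteq NJ$ of countable dimension, there are only countably many $\alpha$ with $N^i_\alpha\ne0$, and by $(*)$ the inverse image of each $N^i_\alpha$ in
$\bigoplus_{\beta>\alpha}N_\beta$ has countable dimension. Let $N^{i+1}$ be generated by $N^i$ and all components of elements of these inverse images.
It again has countable dimension.

Let $N'=\bigcup_iN^i$. By construction $N/N'$ satisfies $(*)$, so it is flat, and $N'$ is pure in $N$.
By (F1) the pure-injective hull of $N'$ is a non-zero summand of $N$, so equals $N$, and hence $N\in\gen{N'}$.
As $N'$ has countable dimension, $N'_\gamma=0$ for some $\gamma$. Thus $N_\gamma=0$.

A dual of $E$ would satisfy $(*)$ by Lemma~\ref{l:star}, and would be non-zero at every vertex since $DE$ is.
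\end{proof}

\section{Transfer}
To obtain a finitely generated example, assume in the next two lemmas that $k$ is uncountable. The field of rational functions $K=k(x)$ then has uncountable dimension,
so we can fix a surjective linear map $\pi:K\to\Gamma$.

Let $\Sigma$ be the path algebra whose modules $X$ consist of vector spaces $V$ and $M$ with linear maps
\[
b:V\to M,\qquad x:M\to M,\qquad a:M\to V.
\]
Let $\X$ be the class of $\Sigma$-modules with the following properties.

\smallskip
(1) Every non-zero polynomial in $x$ acts invertibly on $M$, so that $M$ is a vector space over $K$.

(2) There is a $\Gamma$-module structure on $V$, extending its vector space structure, with $\pi(f)v=afbv$ for $f\in K$ and $v\in V$.

(3) If $f_1,\dots,f_n\in K$ are linearly independent over $k$, the map $V^n\to M$ sending $(v_i)$ to $\sum f_ibv_i$ is injective.

(4) For the same $f_i$, the map $M\to V^n$ sending $m$ to $(af_im)$ is surjective.

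\smallskip
\noindent
Condition (2) amounts to a set of identities between the maps $afb$. Thus $\X$ is definable, and $\Theta X=V$ is a definable functor from $\X$ to $\Gamma$-modules.
Every $\Gamma$-module $V$ is of the form $\Theta X$: take
\[
M=(K\otimes_kV)\oplus\Hom_k(K,V),
\]
with $bv=(1\otimes v,0)$ and $a(f\otimes v,u)=\pi(f)v+u(1)$.

Exchanging $a$ and $b$ identifies $\Sigma^\op$ with $\Sigma$, so the same construction for $\Gamma^\op$ gives a class $\X^\op$ of right $\Sigma$-modules and a functor which we also call $\Theta$.
Duality interchanges (3) and (4). Hence $D$ sends $\X$ to $\X^\op$, and $\Theta DX\cong D\Theta X$.

\begin{lem}
\label{l:endo}
If $X$ is a point of $\X$ or $\X^\op$, then $\Theta X$ is a point or zero.
\end{lem}

\begin{proof}
By symmetry take $X\in\X$. Since $\End(X)$ is local and $V=\Theta X$ is pure-injective, it suffices to extend any $g\in\End_\Gamma(V)$ to an endomorphism of $X$.
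Consider the $K$-linear map
\[
\sigma:M\to\Hom_k(K,V),\qquad\sigma(m)(f)=afm.
\]
Given $u\in\Hom_k(K,V)$, the conditions $afm=u(f)$ on $m$ are finitely solvable by (4). As $X$ is pure-injective, they are solvable, so $\sigma$ is onto.

By (3) we can identify $KbV$ with $K\otimes_kV$. Write $M=KbV\oplus M'$ as a vector space over $K$, and let $g_*$ be the endomorphism of $\Hom_k(K,V)$ induced by $g$.
Define a $K$-linear map $h:M\to M$ to be $1\otimes g$ on $KbV$, and on $M'$ to be any lifting of $g_*\sigma$ through $\sigma$.
By (2), the equation $\sigma h=g_*\sigma$ holds on $KbV$ as well. Thus $ah=ga$, $hb=bg$ and $hx=xh$, as required.
\end{proof}

\begin{lem}
\label{l:sigma}
Some point of $\Zg\Sigma$ has no dual.
\end{lem}

\begin{proof}
Let $E$ be the point of $\Zg\Gamma$ in Lemma~\ref{l:nodual}. It is in the image of $\Theta$, so by Lemmas~\ref{l:lift} and~\ref{l:endo} there is a point $X$ of $\X$ with $\Theta X\cong E$.
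Suppose that $N$ is a dual of $X$. Then $N\in\X^\op$, and
\[
\gen{\Theta N}=\gen{\Theta DX}=\gen{DE}.
\]
By Lemma~\ref{l:endo}, $\Theta N$ is a point, so it is a dual of $E$, which is impossible.
\end{proof}

For any field $k$ and algebras $R$ and $S$, a \emph{representation embedding} is a functor $\Phi=B\otimes_S-$ from all $S$-modules to $R$-modules, with $B$ an $R$-$S$-bimodule which is
free of finite rank over $S$, such that $\Phi$ preserves indecomposability and $\Phi X\cong\Phi X'$ implies $X\cong X'$. Such a functor is definable, so it sends points to points.

\begin{lem}
\label{l:transfer}
If $\Phi$ is a representation embedding, $X$ is a point, and $\Phi X$ has a dual, then $X$ has a dual.
\end{lem}

\begin{proof}
The functor $\Psi=\Hom_{S^\op}(B,-)$ on right modules is definable, and we have $D\Phi\cong\Psi D$ and $D\Psi\cong\Phi D$.
Let $N$ be a dual of $\Phi X$, so that $\gen{N}=\gen{\Psi DX}$. By Lemma~\ref{l:lift}, $N$ is a summand of $\Psi N'$ for some point $N'\in\gen{DX}$.
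Then $D\Phi X\in\gen{\Psi N'}$, so (F3) gives $\Phi X\in\gen{\Phi DN'}$.

By Lemma~\ref{l:lift} again, $\Phi X$ is a summand of $\Phi X'$ for some point $X'\in\gen{DN'}$. Since $\Phi X'$ is indecomposable, $\Phi X\cong\Phi X'$, so $X\cong X'$.
Thus $X\in\gen{DN'}$, which means that $DX\in\gen{N'}$. Hence $\gen{N'}=\gen{DX}$.
\end{proof}

\section{Completion of the proof}
We use Drozd's theorem \cite{Dr,CBbocs} in the following form, which includes infinite-dimensional modules; see \cite{CBgen,BSZ}.
If a finite-dimensional algebra $\Lambda$ over an algebraically closed field is not tame, then there is a representation embedding from $k\langle x,y\rangle$-modules to $\Lambda$-modules.
For any finitely generated algebra $S$ there is a fully faithful representation embedding from $S$-modules to $k\langle x,y\rangle$-modules \cite{Br}, and the two can be composed.

\begin{proof}[Proof of Theorem~\ref{t:main}]
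If $\Lambda$ is tame, then so is $\Lambda^\op$. Both have sober spectrum by Lemma~\ref{l:tame}, so (ii) holds, and (iii) follows from \eqref{e:soberdual}.

If $\Lambda$ is not tame, then there is a representation embedding from $\Sigma$-modules to $\Lambda$-modules. By Lemmas~\ref{l:sigma} and~\ref{l:transfer}, (iii) fails.
It also fails for $\Lambda^\op$, so by \eqref{e:soberdual} the space $\Zg\Lambda$ is not sober.
\end{proof}

The same argument shows that over any uncountable field, the free algebra $k\langle x,y\rangle$ has a point with no dual, as does any algebra which admits a representation embedding from it.

\begin{cor}
Let $\Lambda$ and $\Lambda'$ be finite-dimensional algebras over uncountable algebraically closed fields. If $\Lambda$ is tame and $\Zg\Lambda'$ is homeomorphic to a locally closed
subset of $\Zg\Lambda$, then $\Lambda'$ is tame.
\end{cor}

\begin{proof}
Open and closed subsets of a sober space are sober.
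\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:asym}]
Let $\Gamma$ and $E$ be as in Lemma~\ref{l:nodual}. The closure $C$ of $E$ has a generic point and $DC$ does not.
We enlarge $\Gamma$ so that any homeomorphism has to take one of these sets to the other.

Let $T=\End_k(E)$, with the natural homomorphism $\Gamma\to T$. Since $T$ is von Neumann regular, any coherent functor on $T$-modules is a summand of a finite power of the forgetful functor,
and so is zero if it annihilates a faithful module. Now $E$ is a faithful left $T$-module, and $DE$ is a faithful right $T$-module. Thus a coherent functor on $\Gamma$-modules
annihilates the restrictions of all $T$-modules if and only if it annihilates $E$, and similarly on the right with $DE$.

Choose a set $I$ of cardinality $\kappa$ greater than those of $\Gamma$ and $T$. Let $R$ be the subalgebra of $\Gamma\times T^I$ consisting of the elements $(r,(t_i))$ such that $t_i$ is the image of $r$ for all
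but finitely many $i$. Each $i\in I$ gives a central idempotent of $R$, which acts as $0$ or $1$ on any point. Hence $\Zg R$ is the disjoint union of open sets $Z_i\cong\Zg T$, for $i\in I$, and a closed set $Z_\infty\cong\Zg\Gamma$.
Each of these subspaces has a base of cardinality less than $\kappa$.

Call a point \emph{large} if each of its neighbourhoods contains $\kappa$ pairwise disjoint non-empty open sets. We claim that the large points are exactly those in $C\subseteq Z_\infty$.
No point of $Z_i$ is large. If $N\in Z_\infty\setminus C$, choose a coherent functor $F$ on $\Gamma$-modules with $F(N)\ne0$ and $F(E)=0$. Using the diagonal map $\Gamma\to R$ to regard it as a functor on $R$-modules,
we get a neighbourhood $(F)$ of $N$ contained in $Z_\infty$, so $N$ is not large.
Finally let $N\in C$, and let $F$ be a coherent functor on $R$-modules with $F(N)\neq0$. It gives a functor $F_\infty$ on $\Gamma$-modules via the projection $R\to\Gamma$, and $F_\infty(E)\ne0$.
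A pair of pp formulas defining $F$ has only finitely many coefficients. Thus for all but finitely many $i$, the value of $F$ on a module for the $i$-th copy of $T$ is the value of $F_\infty$ on its restriction to $\Gamma$.
Therefore $(F)$ meets all but finitely many $Z_i$, and $N$ is large.

In the same way, the large points of $\Zg R^\op$ form a subspace homeomorphic to $DC$. The two spectra are therefore not homeomorphic.
Identifying points with the same closure affects neither largeness nor the existence of a generic point.
\end{proof}

It remains to consider persistence modules. The facts (F1)--(F4) hold for modules over a small $k$-linear category \cite{P}, with each variable in a pp formula attached to an object, and with $D$ applied pointwise.
Lemmas~\ref{l:lift} and~\ref{l:transfer} hold with the same proofs when $R$ is such a category, the bimodule $B$ being free of finite rank over $S$ at each object.

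\begin{proof}[Proof of Theorem~\ref{t:pers}]
(a) Write $\rho_{ts}:V_s\to V_t$ for the structure maps of a persistence module $V$. An interval module $k_I$ is isomorphic to its double dual, so it is a point.
Finitely presented persistence modules are direct sums of interval modules, so a coherent functor which annihilates all $k_I$ is zero. Thus the interval modules are dense.

For $s<t$, no interval module lies in both of the open sets defined by $\Ker\rho_{ts}\ne0$ and $V_t\neq0$, so these sets are disjoint. Likewise the sets defined by $\Coker\rho_{ts}\ne0$ and $V_s\ne0$ are disjoint.
Thus if $V$ is a point, $\rho_{ts}$ is an isomorphism whenever $V_s$ and $V_t$ are non-zero. It follows that $V$ is a direct sum of copies of one interval module, so is an interval module.
The same open sets separate any two distinct interval modules.

(b) Choose elements $r_s\in\Gamma$, indexed by the non-zero real numbers, which span $\Gamma$ and include $0$ and $1$. This is possible since $\Gamma$ has dimension $\aleph_1$.
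For a $\Gamma$-module $V$ and $p\in\R^n$, put $|p|=p_1+\dots+p_n$ and
\[
(\Phi V)_p=\begin{cases}
0&(|p|<0),\\
0\oplus V&(|p|=0,\ p_1=0),\\
\{(v,r_{p_1}v):v\in V\}&(|p|=0,\ p_1\ne0),\\
V\oplus V&(|p|>0).
\end{cases}
\]
Distinct elements with $|p|=0$ are incomparable, so the inclusions make $\Phi V$ a persistence module. A homomorphism $\Phi V\to\Phi V'$ is given by one linear map $V\oplus V\to V'\oplus V'$.
This map preserves both summands and the diagonal, so has the form $g\oplus g$. It also preserves the graph of each $r_s$, so $g$ is $\Gamma$-linear.
Thus $\Phi$ is fully faithful, and is a representation embedding. By Lemmas~\ref{l:nodual} and~\ref{l:transfer}, $\Phi E$ is a point with no dual.
Since $\R^n$ is isomorphic to its opposite poset, \eqref{e:soberdual} shows that the spectrum is not sober.
\end{proof}

For finite grids the tame cases are known, see \cite{BBOS}, and Theorem~\ref{t:main} gives the following.

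\begin{cor}
Let $k$ be uncountable and algebraically closed, and let $2\le m\le n$. The Ziegler spectrum of persistence modules indexed by $\{1,\dots,m\}\times\{1,\dots,n\}$ is sober if and only if
$m=2$ and $n\le5$, or $m=n=3$.
\end{cor}

\end{document}
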